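\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\Vb}{\overline V_{k,a}}
\newcommand{\LL}{\mathscr L}
\newcommand{\dd}{\vec d}
\newcommand{\Seg}{\Sigma}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\theconjecture}{\Alph{conjecture}}

\title[Fractional slopes over $p$-adic fields]{Crystalline representations of fractional slope over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field whose residue field has $q$ elements. We consider two-dimensional crystalline representations of $G_F$ whose Hodge--Tate weights are concentrated at one embedding. When $[F:\QQ_p]<q$ we show that a slope outside $\frac12\ZZ$ forces the reduction to be irreducible or scalar on inertia, with no restriction on the prime, the weight, or the size of the slope. For $F=\QQ_p$ and $p$ odd the argument gives the whole conjecture of Breuil, Buzzard, and Emerton. The bound on the degree is asymptotically sharp: there are fields with $[F:\QQ_p]/q$ arbitrarily close to $1$ over which a representation of even weight and slope $\frac13$ has reducible reduction.
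\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\QQ_p$ with ramification index $e$ and residue field of order $q=p^f$. Fix a uniformizer $\pi$ and normalize the valuation $v$ by $v(\pi)=1$; we keep $v_p$ for the usual valuation on $\QQ$. To an integer $k\ge2$ and a non-zero $a\in\overline F$ with $v(a)>0$ there is attached a two-dimensional crystalline representation $V_{k,a}$ of $G_F$. Its Hodge--Tate weights are $(0,k-1)$ at the identity embedding of $F$ and $(0,0)$ at the others, and its $q$-Frobenius has characteristic polynomial $X^2-aX+\pi^{k-1}$ (see section~\ref{secCr}). We call $v(a)$ the slope, and write $\Vb$ for the semi-simplified reduction over $\Fpb$.

\textbf{The conjecture.} Computations of slopes of modular forms led Breuil, Buzzard, and Emerton to the following prediction (conjecture~4.1.1 in~\cite{BG16}), which we state for odd $p$ as in~\cite{Ars}.

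\begin{conjecture}\label{conj}
For $F=\QQ_p$ and $k$ even, $\Vb$ can be reducible only if $v(a)\in\ZZ$.
\end{conjecture}

We ask over which fields $F$ a statement of this kind holds.

\textbf{Known results.} Arsovski~\cite{Ars} proved that for $F=\QQ_p$ and $v(a)\notin\ZZ$ the reduction is irreducible provided that $k\not\equiv3,\dots,2\lceil v(a)\rceil+1\bmod p-1$, and in~\cite{Ars3} he treats the other even classes for slopes below $\frac{p-1}2$. Bhattacharya, Ghate, and Vangala~\cite{BGV} reach slopes below $p-2$ under conditions on $k$. These articles use the local Langlands correspondence for $\mathrm{GL}_2(\QQ_p)$. Liu, Truong, Xiao, and Zhao~\cite{LTXZ} deduce conjecture~\ref{conj} in all slopes from their ghost theorem when $p\ge11$ and the reduction is very generic, and Wang~\cite{Wang} has extended the ghost theorem to non-generic cases. Over unramified extensions of $\QQ_p$, Dousmanis~\cite{Dou} and Guzman~\cite{Guz} compute reductions when the slope is large compared with the weight.

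\textbf{The main theorems in this article.} Our first result is the following.

\begin{theorem}\label{thm1}
Suppose that $[F:\QQ_p]<q$ and that one of the following holds:
\begin{enumerate}
\item[(i)] $v(a)\notin\frac12\ZZ$;
\item[(ii)] $v(a)\notin\ZZ$, $p$ is odd, $k-1\equiv e\bmod2$, and either $f=1$ or $e$ is even.
\end{enumerate}
Then either $\Vb$ is irreducible or inertia acts on it by scalars. If moreover $p$ is odd and $k$ is even, then $\Vb$ is irreducible. In particular, conjecture~\ref{conj} is true.
\end{theorem}

The hypothesis on $F$ allows $p=2$, all unramified fields, $\QQ_p(\mu_p)$, and many wildly ramified fields. Neither the scalar alternative nor the half-integers can be removed in general (section~\ref{secFinal}). One would like to remove the hypothesis on $F$. This is impossible, and the bound $q$ cannot even be replaced by $(1+\varepsilon)q$.

\begin{theorem}\label{thm2}
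For every $\varepsilon>0$ there are an odd prime $p$, a field $F$ with $[F:\QQ_p]<(1+\varepsilon)q$, an even $k$, and an $a$ with $v(a)=\frac13$, such that $\Vb$ is reducible.
\end{theorem}

We expand the periods of $V_{k,a}$ as Hahn series and read off the tame inertia weights from the exponents. Frobenius relates exponents that differ by a factor of $q$, while the Hodge filtration relates exponents that differ by an integer, through Lagrange interpolation. Theorem~\ref{thm1} comes from a weight function on the exponents that is compatible with both relations. Finding one is a problem in plane geometry, which is set up in section~\ref{secDef} and solved in section~\ref{secProp}. Theorem~\ref{thm2} is proved in section~\ref{secEx}, which depends only on section~\ref{secCr}.

Some ingredients have antecedents. The diamonds of section~\ref{secDef} are slices of the octahedra in Han's description of syzygy gaps (see~\cite{Mon}). The reflections of section~\ref{secProp} are counterparts of the ghost duality on near-Steinberg ranges used in~\cite{LTXZ}. Estimating Lagrange polynomials by counting nodes in residue classes is a standard device from the work of Amice and Bhargava on $p$-adic interpolation.

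\section{Crystalline representations}\label{secCr}

From now on $h=k-1$ and $s=v(a)$. Let $C/F$ be a finite extension containing the roots of $X^2-aX+\pi^h$. Equip $D=Ce_1\oplus Ce_2$ with the linear map
\[\varphi e_1=\pi^he_2,\qquad\varphi e_2=-e_1+ae_2,\]
and with the filtration that has jumps $0,h$ and $\mathrm{Fil}^h=Ce_1$. This is a weakly admissible filtered $\varphi_q$-module in the sense of section~3.3 of~\cite{KR}, so it corresponds to a crystalline $C$-representation of $G_F$ whose weights vanish at the other embeddings. Its dual is $V_{k,a}$.

Let $F_0$ be the maximal unramified subfield of $F$, and let $\mathbf B=B_{\rm cris}^+\otimes_{F_0}F\subset B_{\rm dR}^+$, with its $F$-linear $q$-Frobenius $\varphi$. Under the comparison isomorphism, elements of $V_{k,a}$ are maps $D\to\mathbf B\otimes_FC$ that respect $\varphi$ and the filtrations. Evaluation at $e_1$ therefore embeds $V_{k,a}$, $C$-linearly and equivariantly, in
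\[\{P\in\mathrm{Fil}^h\mathbf B\otimes_FC:\ \varphi^2P-a\varphi P+\pi^hP=0\}.\]
We call the elements of the image \emph{periods}.

Choose $u=(\pi,\pi^{1/p},\dots)\in\mathbb C_p^\flat$ and embed $\mathbb C_p^\flat$, over $\Fpb((u))$, in the complete algebraically closed Hahn field $\Fpb((u^\QQ))$. Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. The $\pi$-adic completion of $\mathcal O_{\breve F}((u^\QQ))$ is a flat lift of this perfect field, so it is its ring of $\mathcal O_F$-Witt vectors, with $u^t=[u^t]$. Hence each element of $\mathbf A=W_{\mathcal O_F}(\mathcal O_{\mathbb C_p}^\flat)[1/p]$ has an expansion $\sum_{t\ge0}P_tu^t$, and $\varphi(\sum P_tu^t)=\sum\sigma(P_t)u^{qt}$. For $\rho>0$ put
\[v_\rho(P)=\inf_t\,(v(P_t)+\rho t).\]
The ring $\mathbf B$ lies in the completion of $\mathbf A$ for $v_\rho$ with $\rho=1$. So a period has an expansion with coefficients in $\breve F\otimes_FC$, where $v$ means the least valuation of a component. The \emph{exponents} of $P$ are the $t\in\QQ$ with $P_t\ne0$.

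\begin{lemma}\label{lemPer}
Let $P$ be a period.
\begin{enumerate}
\item We have $\sigma^2P_t-a\sigma P_{qt}+\pi^hP_{q^2t}=0$, and all exponents are positive.
\item The function $v(P_t)+t$ is bounded below and tends to $\infty$ with $t$. Also $v(P_t)\to\infty$ along every strictly decreasing sequence of $t$.
\item For $b\in\QQ$ and $g\in\QQ[X]$ of degree less than $h$ we have $\sum_{t\in b+\ZZ}\pi^{t-b}g(t)P_t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The recurrence is the equation satisfied by $P$, and it forces $P_0=0$. Part (2) holds in $\mathbf A$ and survives completion. The functional in (3) is continuous. It kills $(u-\pi)^h\mathbf A$ because the $h$th finite difference of $g$ is zero, so it factors through $\mathbf A/(u-\pi)^h=B_{\rm dR}^+/\mathrm{Fil}^h$.
\end{proof}

\begin{lemma}\label{lemIn}
Let $t$ be an exponent of a period. Then $\Vb$ is reducible if and only if $(q-1)t\in\ZZ[1/p]$. If this holds and all exponents of all periods lie in $t+\ZZ[1/p]$, then inertia acts on $\Vb$ by scalars.
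\end{lemma}

\begin{proof}
Take an injective character $\chi:\QQ/\ZZ[1/p]\to\Fpb^\times$. The automorphism $u^t\mapsto\chi(t)u^t$ of the Hahn field fixes $\Fpb((u))$, so it preserves $\mathbb C_p^\flat$. By tilting it is an element $\tau$ of the inertia group of $F(\pi^{1/p^\infty})$, and $\tau$ topologically generates the tame inertia group of $F$. Since $(\tau P)_t=[\chi(t)]P_t$, some eigenvalue of $\tau$ on $\Vb$ has the same order as $\chi(t)$. Both eigenvalues have order dividing $q-1$ if $\Vb$ is reducible, and neither does if it is irreducible. Under the last hypothesis, $\tau$ multiplies every period by $[\chi(t)]\in F$.
\end{proof}

\section{Combinatorial definitions}\label{secDef}

In this section, the next one, and section~\ref{secProp}, $e$ may be any positive real number with $ef\le q-1$. We work in the plane with coordinates $(X,Y)$, and $\LL$ is the line $Y=qX$.

\textbf{Walls and alcoves.} For $l\ge0$ the \emph{walls of level $l$} are the lines
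\[X\in p^l\ZZ,\qquad Y\in p^l\ZZ,\qquad Y+X\in\pm h+2p^l\ZZ,\qquad Y-X\in\pm h+2p^l\ZZ.\]
We call them vertical, horizontal, \emph{falling}, and \emph{rising}; the last two kinds are \emph{slanted}. A wall of level $l$ is also a wall of each lower level. The closed regions into which the walls of level $l$ cut the plane are the \emph{alcoves} of level $l$.

The vertical and horizontal walls form squares of side $p^l$. Each square consists of four corner triangles and an inscribed rectangle, some of which may be absent. The four triangles with right angle at $(ip^l,jp^l)$ make up the \emph{diamond}
\begin{equation}\label{eqDia}
|X-ip^l|+|Y-jp^l|\le\operatorname{dist}\big(h,(i+j)p^l+2p^l\ZZ\big).
\end{equation}
For a rectangle $A$ put $\dd(A)=0$. For a triangle $A$ let $\dd(A)$ be the vector $(\pm1,\pm1)$ that is parallel to the hypotenuse and points towards the horizontal leg, hence away from the vertical leg.

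Reflection in a vertical or horizontal wall of level $l$ preserves the alcoves of all levels up to $l$, together with their vectors. Two slanted walls of level $l$ meet only on a vertical or horizontal wall of level $l$. Conversely, if one slanted line through a point of a vertical or horizontal wall of level $l$ is a wall of level $l$, then so is the other.

\textbf{Positions.} For $m\in\ZZ$ put $N=\lfloor m/q\rfloor+1$. Exactly one diagonal $E_m$ of the square $[N-1,N]\times[m,m+1]$ lies on a wall of level $0$. We call $E_m$ an \emph{ordinary position}; it is falling or rising. Let $A_l^+$ and $A_l^-$ be the alcoves of level $l$ that contain the upper and the lower half of this square.

A \emph{special position} is a point $(N,qN)$, with $0\ne N\in\ZZ$, that lies on a falling wall of level greater than $v_p(qN)$. It counts as falling, and the levels $l\le v_p(qN)$ are called \emph{frozen}. Here $A_l^+$ and $A_l^-$ are the alcoves that contain the points of $\LL$ just above and just below it. Positions are ordered by $m$, a special one coming between $E_{qN-1}$ and $E_{qN}$.

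A falling position meets $\LL$ in a single point $(w,qw)$. We have $(q+1)w\in h+2\ZZ$, and $w\in\ZZ$ if and only if the position is special. For every falling position, $A_l^\pm$ contains the points of $\LL$ just above or just below $(w,qw)$.

\textbf{States.} Fix a position $E$. Let $I_l=[M_l-p^l,M_l]$ be the range of $Y$ on the square of level $l$ containing $A_l^+$. The range of $X$ on that square is $q^{-1}I_{l+f}$. For $l\ge1$ let $\Seg_l$ be the segment with \emph{bottom} $e\dd(A_l^-)$ and \emph{top} $e\dd(A_l^+)$, except that $\Seg_l=\{0\}$ if $l$ is frozen. If $E$ lies on a slanted wall of level $l$, then $\Seg_1,\dots,\Seg_l$ are parallel to that wall and contain $0$, their tops being zero or pointing upwards. Otherwise $\Seg_l$ is a single point.

Fix $L$ with $p^L>10h$. A \emph{state} at $E$ is a sequence of points $Z_l=(X_l,Y_l)$, $l\ge0$, constant for $l\ge L$, such that
\[Z_0\in E,\qquad Z_l-Z_{l-1}\in\Seg_l\quad(l\ge1),\qquad H_l\in I_l\quad(l\ge0),\]
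where
\[H_l=Y_l\quad(l<f),\qquad H_l=\tfrac q{q-1}(Y_l-X_{l-f})\quad(l\ge f).\]
We call $Z_l-Z_{l-1}$ \emph{step $l$}, and $Y_L-X_L$ the \emph{length}. A level $l$ is \emph{tight} if it is not frozen and $H_l$ is an endpoint of $I_l$. A state is \emph{strict} if no level is tight.

The states at $E$ form a compact convex set, on which the length is constant if $E$ is rising. Consideration of large $l$ shows that a position in the upper half-plane carrying a state lies in the region
\begin{equation}\label{eqReg}
Y+X\ge h,\qquad Y-X\le h.
\end{equation}
There are finitely many such positions, and for them $A_l^+$ is a rectangle for all $l>L$ unless $E$ lies on $Y-X=h$.

Finally, $E^\circ$ is the part of $E$ on which $(q-1)(N-1)\le Y-X\le(q-1)N$. It is all of $E$ or half of it. We write $Z^*=(X^*,Y^*)$ for its right end.

\begin{center}
\begin{tabular}{r|l}
$h,\ s$ & $k-1$ and $v(a)$\\
$A_l^\pm$ & the alcoves of level $l$ on the two sides of the position\\
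$\Seg_l$ & the allowed values of step $l$\\
$I_l,\ M_l$ & the allowed values of $H_l$, and the largest of them\\
$(w,qw)$ & the point where a falling position meets $\LL$
\end{tabular}
\end{center}

\section{Combinatorial lemmas}

The first three lemmas concern an arbitrary state at a position $E$.

\begin{lemma}\label{lemAlc}
We have $Z_l\in A_l^+\cap A_l^-$ for all $l$. In particular $Y_l\in I_l$ and $qX_l\in I_{l+f}$.
\end{lemma}

\begin{proof}
We use induction on $l$. First, $Y_l\in I_l$: for $l<f$ this is assumed, and otherwise $Y_l$ is a convex combination of $H_l$ and $qX_{l-f}$. If step $l$ is non-zero, it is a positive multiple of $\dd(A)$ for a triangle $A\in\{A_l^+,A_l^-\}$, and $Z_{l-1}\in A$. A ray in this direction leaves $A$ only by crossing the horizontal leg, so $Z_l\in A$. If $A_l^+\ne A_l^-$, the step runs along their common side.
\end{proof}

\begin{lemma}\label{lemPiv}
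Suppose that step $i$ is not the top of $\Seg_i$, that $\max(i,f)\le l<i+f$, and that $H_l=M_l$ and $X_{l-f}\ge X^*$. Then $E$ is ordinary, $Z_{l-f}$ is its right end, and $Y_l=M_l=qN$.
\end{lemma}

\begin{proof}
The points $Z^*,Z_0,\dots,Z_i$ lie on one slanted wall, so $Y_{l-f}-X_{l-f}\le Y^*-X^*$. Step $i$ rises by less than $e$, so $Y_l-Y_{l-f}<ef\le q-1$. Therefore
\[(q-1)M_l/q=Y_l-X_{l-f}<Y^*-X^*+q-1\le(q-1)(N+1).\]
The integer $M_l/q$ is at least $N$, and at least $N+1$ if $E$ is special. So $E$ is ordinary, $M_l=qN$, and $Y^*-X^*>(q-1)(N-1)$. The last inequality means that $Z^*$ is the right end of $E$, so $X^*=N$. Lemma~\ref{lemAlc} gives $X_{l-f}\le N$, and the claims follow.
\end{proof}

\begin{lemma}\label{lemFall}
Suppose that $E$ is falling.
\begin{enumerate}
\item If $\dd(A_n^+)$ points upwards, then $(M_n/q,M_n)$ lies in $A_n^+$ and in the interior of its diamond.
\item Let $l=j+f$ with $j\ge0$, and suppose that $H_l=M_l$ and $Y_l-Y_j<q-1$. Suppose also that for $j<n\le l$ step $n$ is zero or is the top of $\Seg_n$. Then $A_j^+$ is a triangle with a leg on the line $X=M_l/q$.
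\end{enumerate}
\end{lemma}

\begin{proof}
(1) Follow $\LL$ upwards from inside $A_n^+$. It moves away from the hypotenuse since $q>1$, and it meets vertical walls only at points of horizontal walls of the same level. So it reaches the horizontal leg.

(2) Write $M_l=qN_1$, so that $Y_j-X_j>(q-1)(N_1-1)$. Let $n\le j$ be the last level whose step increases $Y-X$, with $n=0$ if there is none. If $E$ is special then $n\ne0$, since $Y_0-X_0=(q-1)w$ and $w\le N_1-1$. Thus in all cases $\dd(A_n^+)=(-1,1)$, and $A_n^+$ has its right angle at a point $(N_2,M_n)$ with $N_2\le N_1$. It suffices to prove that
\[Y_j-X_j\le(q-1)N_2,\]
for then $N_2=N_1$, and $A_j^+\supset A_n^+$ has a side on $X=N_1$.

By (1) we have $M_n\le qN_2$. If $M_n<qN_2$, then $M_n\le qN_2-p^n$, and
\[Y_j-X_j\le Y_n-X_n\le M_n-(N_2-p^n)\le(q-1)N_2.\]
If $M_n=qN_2$, then $M_{n+f}=M_n$, and $A_{n+1}^+,\dots,A_{n+f}^+$ are triangles with a leg on $Y=M_n$. Their vectors point upwards. So a downward step at one of these levels is not a top; it is then a multiple of $(1,-1)$ and has level at most $j$. If these steps descend by $\Delta$ in total, then
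\[Y_j-X_j\le Y_n-X_n-2\Delta\le Y_{n+f}-X_n\le(q-1)N_2.\qedhere\]
\end{proof}

The symmetry $Z\mapsto-Z$ gives versions of lemmas~\ref{lemPiv} and~\ref{lemFall} for the lower endpoint of $I_l$, when $l$ is not frozen.

\begin{lemma}\label{lemLand}
Let $N\ge1$ and $0\le b<q$ be integers such that $z=(N,qN+b)$ lies on a slanted wall of level $0$. Put $\lambda=\max(v_p(N),v_p(qN+b))$. There is a position $E'\ni z$, later than $E_{qN-1}$ and with $I_f(E')=[qN,q(N+1)]$, such that:
\begin{enumerate}
\item $0\in\Seg_n(E')$ if $n\le\lambda$ and $z$ lies on a slanted wall of level $n$;
\item $e\dd(A)\in\Seg_n(E')$ for every alcove $A\ni z$ of level $n>\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most one wall of level $\lambda+1$ passes through $z$, and it is slanted. If there is a falling one, take $E'=E_{qN+b-1}$ when $b>0$, and the special position $z$ when $b=0$. Otherwise take the rising position $E_{qN+b}$. In (1) both slanted lines through $z$ are walls of level $n$. In (2) the alcove $A$ is one of $A_n^\pm(E')$.
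\end{proof}

\section{Computing $\Vb$}

Consider a falling position in the region~\eqref{eqReg}, and put
\[x=\tfrac12\big(\tfrac h{q-1}-w\big),\qquad y=\tfrac12\big(\tfrac h{q-1}+w\big),\qquad S=(x,qx)\cup(y,qy).\]
Then $y-qx=\frac12((q+1)w-h)$ is a non-negative integer, and $qy-x=y-qx+h$. Also $x>0$. Otherwise $(w,qw)$ would lie on $Y-X=h$, which is a wall of every level; the position would be special, and two slanted walls of a non-frozen level would meet at it.

Let $\Omega$ be the set of positive rationals outside $\{x,y\}+\ZZ[1/p]$. It is stable under multiplication by $q^{\pm1}$. For $b\in S\cap\Omega$ the set $S\cap(b+\ZZ)$ has exactly $h$ elements. Let $\ell_b$ be the polynomial of degree $h-1$ that is $1$ at $b$ and $0$ at the others. By lemma~\ref{lemPer}, every period satisfies
\begin{equation}\label{eqLag}
P_b=-\sum_{t\in(b+\ZZ)\setminus S}\pi^{t-b}\ell_b(t)P_t.
\end{equation}

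\begin{lemma}\label{lemWt}
Suppose that the position carries a strict state of length $h-2s$. Then there are $\epsilon>0$ and $\Psi:\RR\to\RR$, with $\Psi(t)-t$ bounded, such that:
\begin{enumerate}
\item $v(\pi^{t-b}\ell_b(t))\ge\Psi(t)-\Psi(b)$ for $b\in S\cap\Omega$ and $t\in(b+\ZZ)\setminus S$;
\item $\Psi(qt)-\Psi(t)-s$ has the sign of $t-x$, and absolute value at least $\epsilon|t-x|$;
\item $\Psi(qt)-\Psi(t)-(h-s)$ has the sign of $t-y$, and absolute value at least $\epsilon|t-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $\Psi(t)=\epsilon t+\sum_{l\ge0}\psi_l(t)$. Each $\psi_l$ is prescribed outside certain \emph{free} intervals. On a free interval it is at first only required to lie between its values at the two endpoints.

We ask that $\psi_0(t+1)=\psi_0(t)+1-\epsilon$, $\psi_0(x)=0$, and $\psi_0(y)=X_0-\epsilon w$. This is consistent when $w\in\ZZ$, because then $X_0=w$. The free intervals are the gaps of $\{x,y\}+\ZZ$. Since $X_0+Y_0=(q+1)w$, we get $\psi_0(qy)-\psi_0(qx)=Y_0-\epsilon qw$.

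For $l\ge1$ we define $\psi_l$ on the circle $\RR/p^l\ZZ$. Let $\mathcal N_l(t)$ be the number of points of $S$ in $t+p^l\ZZ$. It jumps up by one at $x$ and at $y$, and down by one at $qx$ and at $qy$; we ignore its values at these points. Consider the arc $U$ between $x$ and $y-ip^l$, and the arc $U'$ between $qx$ and $qy-jp^l$. Their lengths are $|w-ip^l|$ and $|qw-jp^l|$, and the distance between their midpoints is half the right side of~\eqref{eqDia}. So the closed arcs are disjoint exactly when $(w,qw)$ is interior to that diamond, and they touch when it is on the boundary.

If step $l$ is zero, put $\psi_l=0$. Then $(w,qw)$ is interior to no diamond of level $l$, so the upward and downward jumps alternate, and $\mathcal N_l$ varies by at most one.

Otherwise step $l$ is $\kappa\dd(A)$ for a triangle $A\ni(w,qw)$ and some $\kappa\in(0,e]$. Take the arcs belonging to the diamond of $A$. Going round the circle we meet $U$, a gap, $U'$, and a second gap, and on these $\mathcal N_l$ takes values $n,n+1,n,n-1$. Put $\psi_l=\kappa$ on the first closed gap and $\psi_l=0$ on the second, and let $U$ and $U'$ be free. If $\kappa<e$, then $(w,qw)$ is on the hypotenuse, and one of the gaps is a point.

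In every case $e\mathcal N_l-\psi_l$ varies by at most $e$, and
\[\psi_l(y)-\psi_l(x)=X_l-X_{l-1},\qquad\psi_l(qy)-\psi_l(qx)=Y_l-Y_{l-1}.\]
Counting the factors of $\ell_b(t)$ in residue classes gives
\[v(\ell_b(t))=\sum_{l>v_p(t-b)}e\big(\mathcal N_l(t)-\mathcal N_l(b)+1\big)\ge\sum_{l\ge1}\big(\psi_l(t)-\psi_l(b)\big).\]
This proves (1) for all choices on the free intervals. Moreover, $\Psi(qx)-\Psi(x)$ and $\Psi(qy)-\Psi(y)$ have sum $h$ and difference $Y_L-X_L$, so they are $s$ and $h-s$.

It remains to choose the free values. For $0\le l\le L+f$ put
\[G_l(t)=\sum_{n\le l}\psi_n(t)-\sum_{n\le l-f}\psi_n(t/q),\qquad\Lambda_l=\{qx,qy\}+p^l\ZZ.\]
With $\gamma_l=1$ for $l<f$ and $\gamma_l=1-1/q$ otherwise, we have
\[G_l(t+p^l)-G_l(t)=(1-\epsilon)\gamma_lp^l,\qquad G_l(qy)-G_l(qx)=\gamma_l(H_l-\epsilon qw).\]
If $l$ is frozen, $\Lambda_l$ is a single coset. If not, $qw$ and $H_l$ are both interior to $I_l$. So for small $\epsilon$ each $G_l$ is strictly increasing on $\Lambda_l$. These values of $G_l$ do not depend on the free choices.

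Call a function $g$ \emph{good} on $J=[t_0,t_1]$ if $g(t_0)\le g\le g(t_1)$ on $J$. The function $G_0$ is good on each gap of $\Lambda_0$. Let $l\ge1$, and let $J$ be a gap of $\Lambda_l$. The difference $G_l-G_{l-1}$ consists of $\psi_l(t)$ and, if $l\ge f$, of $-\psi_{l-f}(t/q)$. For each of these terms, either $J$ (respectively $J/q$) is one of its free intervals, or the term is good on $J$ whatever the choices. Let $g$ be the sum of $G_{l-1}$ and the terms of the second kind. Then $g(t_0)<g(t_1)$. Let
\[\vartheta(t)=\frac{g(t)-g(t_0)}{g(t_1)-g(t_0)},\quad\text{truncated to }[0,1].\]
We require each term $\psi$ of the first kind to satisfy $\psi(t)=(1-\vartheta(t))\psi(t_0)+\vartheta(t)\psi(t_1)$ on $J$.

Up to periodicity, this imposes exactly one equation on each free value, and its right side depends continuously on finitely many free values. So we are asking for a fixed point of a continuous self-map of a product of compact intervals. One exists by the Schauder--Tychonoff theorem.

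For such a choice $G_l$ is good on the gaps of $\Lambda_l$, by induction on $l$. Indeed $\Lambda_l\subset\Lambda_{l-1}$, so $g$ is good on $J$ and no truncation occurs, and then $G_l$ is an affine function of $\vartheta$ on $J$. Finally,
\[\Psi(qt)-\Psi(t)=\epsilon(q-1)t+G_{L+f}(qt),\]
which gives (2) and (3).
\end{proof}

\begin{lemma}\label{lemDes}
Suppose that either $s<h/(q+1)$ and the position carries a strict state of length $h-2s$, or $s\ge h/(q+1)=w$. Then all exponents of all periods lie in $\{x,y\}+\ZZ[1/p]$.
\end{lemma}

\begin{proof}
Let $P$ be a period. We construct $\eta>0$ and a function $\mu:S\cap\Omega\to\RR\cup\{\infty\}$, bounded below, with the following property. Whenever $\mu(b)<\infty$, there are $t\in(b+\ZZ)\cap\Omega$, a point $\xi\in\{x,qx,y,qy\}$, and a non-zero integer $j$ of the sign of $\xi-t$, such that
\begin{equation}\label{eqDes}
q^jt\in S,\qquad\mu(b)\ge\mu(q^jt)+\eta|t-\xi|.
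\end{equation}

In the first case write $P=P'+P''$, where $P'$ and $P''$ are eigenvectors of $\varphi$ with eigenvalues of valuations $s$ and $h-s$. Put $\nu'(t)=v(P'_t)+\Psi(t)$, and define $\nu''$ likewise. By lemma~\ref{lemWt}, if $t\in\Omega$ is outside $(x,qx)$, if $\xi$ is the nearer endpoint, and if $q^jt\in(x,qx)$, then
\[\nu'(t)\ge\nu'(q^jt)+(\epsilon/q)|t-\xi|.\]
The same holds for $\nu''$ and $(y,qy)$. Let $\mu=\nu'$ on $(x,qx)$ and $\mu=\nu''$ on $(y,qy)$. For $b\in(x,qx)$, equation~\eqref{eqLag} and part (1) of lemma~\ref{lemWt} show that $\nu'(b)$ is at least one of $\nu''(b)$, $\nu'(t)$, $\nu''(t)$ with $t\in(b+\ZZ)\setminus S$. This gives~\eqref{eqDes}, and the case $b\in(y,qy)$ is the same.

In the second case $y=qx$ and $h=(q^2-1)x$. The interpolation nodes are consecutive, so $\ell_b(t)\in\ZZ$. Put $\mu(t)=v(P_t)+t$. The recurrence of lemma~\ref{lemPer} and the inequality $s\ge(q-1)x$ give
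\begin{align*}
\mu(t)&\ge\min(\mu(qt),\mu(q^2t))+(x-t)&&\text{for }t<x,\\
\mu(t)&\ge\min(\mu(t/q),\mu(t/q^2))+\tfrac12(t-qy)&&\text{for }t>qy.
\end{align*}
Iterating these and using~\eqref{eqLag}, we again obtain~\eqref{eqDes}.

In both cases $P$ has no exponent in $\Omega$ if $\mu$ is identically $\infty$. Otherwise~\eqref{eqDes} produces an infinite sequence $b_{n+1}=q^{j_n}t_n$ along which $\mu$ decreases. The numbers $\delta_n=t_n-\xi_n$ are non-zero, and they tend to $0$ since $\mu$ is bounded below. So the $j_n$ are bounded. From
\[\xi_{n+1}+\delta_{n+1}\equiv q^{j_n}\xi_n+q^{j_n}\delta_n\bmod\ZZ\]
it follows that $\delta_{n+1}=q^{j_n}\delta_n$ for large $n$. If these $\delta_n$ were negative, then $j_n>0$ and they would not tend to $0$. So they are positive, and $(b_n)$ has a strictly decreasing subsequence. Along a further subsequence the coefficients of one of $P,P',P''$ have bounded valuation. As $P'$ and $P''$ are linear combinations of $P$ and $\varphi P$, this contradicts part (2) of lemma~\ref{lemPer}.
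\end{proof}

\section{Proof of theorem~\ref{thm1}}\label{secProof}

We derive the theorem from the following statement, which is proved in the next section.

\begin{proposition}\label{prop}
Suppose that $ef\le q-1$ and $0<s<h/(q+1)$. Then some falling position in the region~\eqref{eqReg} carries a state of length $h-2s$.
\end{proposition}

\begin{proof}[Proof that proposition~\ref{prop} implies theorem~\ref{thm1}]
Suppose first that $s<h/(q+1)$. We show that the state given by the proposition can be made strict without changing its length.

Let $i_0$ be the largest level whose step is not an endpoint of its segment, with $i_0=0$ if there is none. For $n\ge i_0$ we have
\[Y_n+X_n\in h+2\ZZ,\qquad Y_n-X_n\in h-2s+2\ZZ,\]
and hence $Y_n\notin\ZZ$. So no level $l$ with $i_0\le l<f$ is tight. A level $l\ge i_0+f$ can be tight only if
\[h-2s+Y_l-Y_{l-f}\in(q-1)\ZZ+2\ZZ.\]
Since $Y_l-Y_{l-f}\in e\ZZ$, this is impossible under (i), and also under (ii) with $e$ even. The only remaining possibility is that $f=1$, that $p,e,h,2s$ are odd, and that step $l$ is zero.

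If such a tight level exists, let $i$ be the largest one; otherwise put $i=i_0$. In the former case suppose, by symmetry, that $H_i=M_i$, and let $c=(M_i/q,M_i)$. By lemma~\ref{lemFall}, $A_{i-1}^+$ belongs to a diamond centred on the vertical line through $c$, at or below $c$. This diamond contains $c$, because $Y-X$ has the same value at $Z_{i-1}$ as at $c$. By parity $c$ is on no slanted wall, so it is the centre. Thus $\dd(A_i^+)$ points upwards, and step $i$, being zero, is not the top of $\Seg_i$.

If $i=0$ the state is now known to be strict. Otherwise $E$ and $Z_0,\dots,Z_i$ lie on one falling wall, and every tight level $l\ge i$ satisfies $\max(i,f)\le l<i+f$. If such an $l$ is tight at the upper endpoint, then $X_{l-f}<X^*$ by lemma~\ref{lemPiv}, since $Y_l\notin\ZZ$. Likewise, if such an $l'$ is tight at the lower endpoint, then $Z_{l'-f}$ is strictly to the right of the left end of $E^\circ$. If both occur, then $H_l-H_{l'}\ge q$, and so
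\[X_{l'-f}-X_{l-f}\ge q-1-e(f-1)>0.\]
We can therefore choose $Z^\circ$ in the relative interior of $E^\circ$, strictly to the right of all these $Z_{l-f}$ and strictly to the left of all these $Z_{l'-f}$. (For a special position, $Z^\circ$ is the position itself.)

Replace $Z_n$ by $Z_n+\epsilon(Z^\circ-Z_n)$ for $n<i$, with $\epsilon>0$ small. The steps below level $i$ are scaled by $1-\epsilon$, so they stay in their segments. So does step $i$: either it was interior, or it was not the top and it moves upwards. Each tight $H_l$ with $l\ge i$ moves into the interior of $I_l$. For non-frozen $l<i$, the number $H_l$ moves towards its value on the constant sequence $Z^\circ$, which is interior to $I_l$. The new state is strict.

If $s\ge h/(q+1)$, we instead take the falling position with $w=h/(q+1)$. In either case lemma~\ref{lemDes} applies. We have $y\equiv qx$ and $(q-1)x\equiv w$ modulo $\ZZ$, and $(q+1)w\in\ZZ$. By lemma~\ref{lemIn}, $\Vb$ is irreducible if $w\notin\ZZ$, and scalar on inertia if $w\in\ZZ$. If $p$ and $h$ are odd, then $(q+1)w\in h+2\ZZ$ rules out $w\in\ZZ$.
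\end{proof}

\section{Proof of proposition~\ref{prop}}\label{secProp}

There are finitely many positions in~\eqref{eqReg}, the states are bounded, and the conditions defining them are closed in $e$. So we may assume that $ef<q-1$, with $e$ real, and obtain the case of equality as a limit.

\emph{Continuation claim.} Let $E$ be a position in~\eqref{eqReg} that carries a state and does not lie on $Y-X=h$. Then some state at $E$ has the same length as a state at a later position.

The claim implies the proposition. The constant sequence $(w,qw)$ with $w=h/(q+1)$ is a state of length $(q-1)w<h-2s$. Let $E$ be the last position that carries a state of length at most $h-2s$. It does not lie on $Y-X=h$, where all states have length $h$. By the claim, $E$ also carries a state of length greater than $h-2s$. So $E$ is falling, and by convexity it carries a state of length exactly $h-2s$.

\emph{Proof of the continuation claim.} Choose a state at $E$ with $Y_L$ maximal. Let $i$ be the largest level whose step is not the top of its segment, with $i=0$ if there is none. Then $i\le L$. If $E$ is special and $i=0$, the same sequence is a state at $E_{qN}$, so we exclude this case.

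For small $\epsilon>0$, move the points parallel to the slanted wall containing $E$, as follows. Each $Z_n$ with $n\ge i$ is raised by height $\epsilon$. Each $Z_n\ne Z^*$ with $n<i$ is moved towards $Z^*$ by height $\epsilon$. The steps below level $i$ are unchanged or shortened, and step $i$ is unchanged or slightly raised. So all steps stay in their segments.

For $l<i$, let $H_l^*\in I_l$ be the value of $H_l$ on the constant sequence $Z^*$. Then $H_l-H_l^*$ is a fixed multiple of $Y_l-Y^*$ or of $(Y_l-Y^*)\pm(Y_{l-f}-Y^*)$. It is unchanged or moves towards $0$, so $H_l$ stays in $I_l$. For $l\ge i$ the number $H_l$ does not decrease. By maximality, there is an $l\ge i$ for which $H_l=M_l$ and $H_l$ strictly increases. This leaves three cases:
\begin{itemize}
\item[(a)] $l<f$;
\item[(b)] $f\le l<i+f$ and $X_{l-f}\ge X^*$;
\item[(c)] $l\ge i+f$ and $E$ is falling.
\end{itemize}
Let $R$ be the reflection in the line $Y=M_l$. The symbols $A_n^\pm$, $I_n$, $M_n$ continue to refer to $E$.

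In cases (a) and (b), $E$ is ordinary and $Y_l=M_l$; in case (b) this is lemma~\ref{lemPiv}. Let $n$ be least with $Y_n=M_l$. Either $n=0$, or step $n$ points upwards and ends on the horizontal leg of $A_n^+$. In both cases $A_n^+$, and hence $A_l^+$, has a side on $Y=M_l$. If $p^{l+1}$ divided $M_l$, then $\dd(A_{l+1}^+)$ would point upwards and we would have $Y_{l+1}=M_{l+1}+e$, contrary to lemma~\ref{lemAlc}. Therefore
\begin{equation}\label{eqMir}
v_p(M_l)=l,\qquad RA_l^+\subset A_n^+\quad\text{for all }n>l.
\end{equation}

\smallskip
$\bullet$ \emph{Case (a).} Since $v_p(M_l)<f$, the segment $RE$ is a later position. Consider the sequence
\[RZ_0,\ \dots,\ RZ_l=Z_l,\ Z_{l+1},\ \dots.\]
The conditions of level at most $l$ for a state at $RE$ hold by symmetry. For $n>l$, equation~\eqref{eqMir} gives $A_n^-(RE)=A_n^+$, and both step $n$ and $H_n$ are unchanged. So this is a state of the same length.

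\smallskip
$\bullet$ \emph{Case (b).} Here $M_l=qN$ and $v_p(N)=l-f$, and $Z_{l-f}=(N,qN-b)$ for an integer $b$ with $0\le b\le ef$. Apply lemma~\ref{lemLand} to $z=RZ_{l-f}$. This gives $\lambda\in[l-f,l]$ and a later position $E'$.

We check that $Z_{l-f}$, and hence $z$, lies on a slanted wall of each level $n\le\lambda$, and that step $n$ is zero for $l-f<n\le\lambda$. For $n\le l-f$ the first assertion holds because $l-f<i$. For larger $n$ we may assume inductively that $Z_{n-1}=Z_{l-f}$. This point is on a horizontal wall of level $n$ and on no vertical one, so a non-zero step would leave the square. Thus step $n$ is zero. Then $Z_{n-1}$ lies on a slanted wall or in a rectangle, and a rectangle meets horizontal walls only at its vertices.

Now put
\[Z'_n=z\quad(n\le l-f),\qquad Z'_n=RZ_n\quad(l-f\le n\le l),\qquad Z'_n=Z_n\quad(n\ge l).\]
The point $z$ lies in $RA_n^\pm$ for $n\le l$, and in $A_n^+$ for $n>l$ by~\eqref{eqMir}. So by lemma~\ref{lemLand} all steps are allowed at $E'$. For $n<f$ we have $H'_n\in I_n(E')$: if $n\le\lambda$ then $Z'_n=z$, and otherwise $Z'_n$ lies in $RA_n^+$, whose square has $z$ in its interior. For $f\le n\le l$ we have $X'_{n-f}=N$ and $qN\le Y'_n\le qN+ef$, so $H'_n\in[qN,q(N+1)]\subset I_n(E')$. For $n>l$, both $H_n$ and $I_n$ are unchanged. So $(Z'_n)$ is a state at $E'$ of the same length.

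\smallskip
$\bullet$ \emph{Case (c).} Take $l$ as large as possible with $H_l=M_l$. Put
\[j=l-f,\qquad N_1=M_l/q,\qquad c=(N_1,qN_1),\qquad\delta=Y_l-Y_j.\]
All steps above level $j$ are tops, $\delta\le ef<q-1$, and $Y_j-X_j=(q-1)N_1-\delta$. By lemma~\ref{lemFall}, $A_j^+$ is a triangle with a leg on $X=N_1$.

If $p^{j+1}$ divided $N_1$, the same would be true of $A_{j+1}^+$. Then $X_{j+1}=X_j-e$, so $H_{l+1}\ge H_l=M_{l+1}$, contrary to the choice of $l$. Hence $v_p(N_1)=j$. Let $\zeta$ be a point of $\LL$ just above $(w,qw)$, and let $\zeta'$ be its mirror image in $X=N_1$. As this line is not a wall of level $j+1$, we have $\zeta'\in A_n^+$ for all $n>j$.

Next we show that $c\in A_l^+$. Suppose that $\delta>0$, and let $n\in(j,l]$ be the level of the last upward step in this range. Then
\[M_n\ge Y_n\ge Y_l=(q-1)N_1+X_j\ge qN_1-p^j.\]
So $M_n=qN_1$. By lemma~\ref{lemFall}, $c$ lies in $A_n^+$ and on no slanted wall of level $n$. Suppose instead that $\delta\le0$. The diamond of $A_j^+$ is centred on $X=N_1$, at or below $c$, and contains a point with $Y-X\ge(q-1)N_1$. So it contains $c$. The segment from $\zeta$ to $c$, with $c$ removed, lies in the interior of this diamond and above the line $Y=qN_1-2p^j$. It therefore meets no wall of level $j+1$, and $c\in A_{j+1}^+$.

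Assume first that $c$ lies on a slanted wall of level $l$. Then $\delta\le0$, and both slanted lines through $c$ are walls of level $l$. For $j<n\le l$ the alcove $A_n^+$ has a vertex at $c$ between these two lines, so it is a rectangle. Hence $Z_j=\dots=Z_l$, and $c-Z_j$ is a multiple of $(1,1)$. Put
\[Z'_n=c\quad(n\le j),\qquad Z'_n=Z_n+c-Z_j\quad(n\ge j).\]
The length and the $H_n$ with $n>l$ are unchanged, and $H'_n=qN_1$ for $n\le l$. By lemma~\ref{lemLand} with $z=c$, this is a state at a later position.

Assume finally that $c$ lies on no slanted wall of level $l$. Then $c$ is interior to $A_{l+1}^+$, so $RA_l^+\subset A_{l+1}^+$. The reflection in the point $c$ preserves $\LL$ and the walls of level at most $j$, so $E'=2c-E$ is a later position. (If $E$ is special, then $j\ge i>v_p(qw)$, and $E'$ is special with the same frozen levels.) Since $2c-\zeta=R\zeta'$, we have
\[A_n^-(E')=RA_n^+\quad(j<n\le l),\qquad A_n^-(E')=A_n^+\quad(n>l).\]
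Put $Z'_n=2c-Z_n$ for $n\le j$. For $j<n\le l$ take the old step with its vertical component negated, and for $n>l$ take the old step. All these steps are allowed at $E'$. For $n\le l$ we have $H'_n=2qN_1-H_n\in I_n(E')$. The coordinates $X_n$ with $n\ge j$ and $Y_n$ with $n\ge l$ all increase by the same amount $2(N_1-X_j)=2(qN_1-Y_l)$. So the length and the $H_n$ with $n>l$ are unchanged. This proves the claim, and with it proposition~\ref{prop}.\qed

\section{Proof of theorem~\ref{thm2}}\label{secEx}

\textbf{The example.} Let $r\ge100$ be even, and let $p>2r$ be a prime with $p\equiv r+1\bmod2r$. Put $f=r+1$ and $e=(q-1)/r$. Then $e$ is odd, and $e\equiv(p-1)/r\not\equiv0,1\bmod p$. Let $F=F_0(\pi)$, where $F_0$ is unramified of degree $f$ and $\pi^e=p$. Thus
\[[F:\QQ_p]=(1+1/r)(q-1).\]
Put $d=(p-1)/2$, choose $g\in\{1,\dots,p-1\}$ with $g(e-1)\equiv-d\bmod p$, and set
\[\theta=1+dp^r+gq,\qquad h=(q-1)\theta+e,\qquad\alpha=\pi^{1/3},\qquad a=\alpha+\pi^h/\alpha.\]
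Then $k=h+1$ is even and $v(a)=\frac13$. As $r$ is arbitrarily large, it is enough to prove that $\Vb$ is reducible. We take $C=F(\alpha)$, so that $\breve F\otimes_FC$ is a field with value group $\frac13\ZZ$.

\textbf{Binomial estimates.} Put $z=u/\pi$, $z_1=\varphi(z)=u^q/\pi$, and $\rho=8/(7q)$. Then $v_\rho(z^{-1})=1-\rho$, $v_\rho(z_1)=\frac17$, and $e\rho<\frac1{80}$. Let $W=h+\theta=q\theta+e$, and consider the rational function
\[K=\tbinom{W-1}{\theta}^{-1}z^{-\theta}(1-z)^{-h}.\]
Its expansion at $z=0$ is $\sum_{m\le\theta}c_mz^{-m}$, where $c_0=1$ and
\[c_m=\prod_{i=1}^m\frac{\theta+1-i}{W-i},\qquad c_{-n}=\prod_{i=1}^n\frac{W-1+i}{\theta+i}\qquad(m,n>0).\]
Put $J=\sum_{m=0}^\theta c_mz^{-m}$, $A=c_e\pi^e$, and $B=c_{e+q}\pi^{e+q-1}$.

\begin{lemma}\label{lemEst}
The numbers $A$ and $B$ are units, and $A+hB\equiv0\bmod\pi$. Moreover,
\[v_\rho\big(u^e(J-K-1)-A-Bz_1^{-1}\big)\ge\tfrac56,\qquad v_\rho(\varphi(J-K))\ge\tfrac17.\]
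\end{lemma}

\begin{proof}
For each $l\ge1$ we count the factors divisible by $p^l$ in the numerator, less those in the denominator. Each count is at least $-1$.

Consider $c_m$ with $0<m\le\theta$. For $l\le r$ the relevant indices are $i\equiv2$ in the numerator and $i\equiv e$ in the denominator. As $e\not\equiv1\bmod p$, the count is non-negative, and it is zero for $m=e$. For $l=f$ the first such indices are $2+dp^r>e$ and $e$. For $l>f$ the denominator contributes nothing when $m<e+q$, and for $l\ge2f$ it contributes nothing at all. Hence $v(c_e)=-e$, and
\[v(c_m)\ge0\quad(m<e),\qquad v(c_m)\ge-e\quad(m<e+q),\qquad v(c_m)\ge-ef=-(e+q-1).\]
Since $\pi^{q-1}=p^r$, Lucas's theorem gives
\[\frac BA=\frac{p^r\binom{\theta-e}q}{(\theta-1)\binom{q\theta-1}{q-1}}\equiv\frac gd\bmod p.\]
As $h\equiv e-1\bmod p$, the assertions about $A$ and $B$ follow from the choice of $g$.

The bounds above give $v_\rho(u^ec_mz^{-m})\ge1-\frac17-\rho>\frac56$ for $0<m\le\theta$ with $m\ne e,e+q$. Also $v_\rho(K)\ge W(1-\rho)-e\log_pW>1$. This proves the first inequality.

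For $c_{-n}$ the counts with $l\le r$ are non-negative, again because $e\not\equiv1\bmod p$. Those with $l\ge f$ are non-negative unless $n\ge q/2$, and then at most $2+n/q$ of them are negative. So $c_{-n}$ is integral for $n<q/2$, and otherwise $v(c_{-n})\ge-5n/r$. Since $\varphi(J-K)=-\sum_{n\ge1}c_{-n}z_1^n$, the second inequality follows.
\end{proof}

\textbf{An approximate Frobenius matrix.} Let $P=P'+P''$ be a non-zero period, where $\varphi P'=\alpha P'$ and $\varphi P''=\pi^h\alpha^{-1}P''$. By these equations the valuations of the coefficients are bounded below by $-O(\log(2+t))$. By lemma~\ref{lemPer}, the part of $P$ in each class modulo $\ZZ$ vanishes to order $h$ at $z=1$. So $P$ is divisible by $(1-z)^h$, class by class, and $KP$ is a series with $v_{\rho'}(KP)>-\infty$ for all $\rho'>0$. Its coefficients are finite combinations of the $P_{t+\theta-n}$ with $n\ge0$, so its terms of bounded valuation have well-ordered exponents. The series $Q_0,Q,Q_1,Q_2$ below share these properties.

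Put $Q_0=KP-JP'$ and $U=(1-z^{-1})^h(1-z_1)^{-h}$. We compute in the space of series with finite $v_\rho$, on which $1-z$ and $1-z_1$ are invertible. We have $KP''=Q_0+(J-K)P'$ and, as $h$ is odd, $\pi^h\varphi(K)/K=-u^eU$. Hence
\[\varphi Q_0+\alpha\varphi(J-K)P'=-\alpha^{-1}u^eU\big(Q_0+(J-K)P'\big).\]
Put
\[\gamma=-\alpha B,\qquad T=Bu^{-e}z_1^{-1}\big((1-z_1)^h-1+hz_1\big),\qquad Q=Q_0-(\gamma/u+T)P'.\]
Using $\alpha^3=\pi$, the equation becomes
\[\varphi Q=-\alpha^{-1}u^eU\big(Q+(1+\gamma/u)P'\big)+\mathcal EP',\]
where
\[\mathcal E=-\alpha^{-1}\big[u^eU(T+J-K-1)-Bz_1^{-1}\big]-\alpha\varphi(T+J-K).\]
By lemma~\ref{lemEst}, $u^e(T+J-K-1)$ equals $Bz_1^{-1}(1-z_1)^h$ up to terms with $v_\rho\ge\frac56$. This is where the congruence $A+hB\equiv0$ is used. So the bracket has $v_\rho\ge\frac56$. Also $v_\rho(\varphi T)\ge(q-e)q\rho-1>1$. Therefore $v_\rho(\mathcal E)\ge\frac13+\frac17$.

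Now put $Q_1=-Q-P'$, $Q_2=P'-(u/\gamma)Q_1$, and $\lambda=\alpha/\gamma$, which is a unit. Then
\[Q+(1+\gamma/u)P'=(\gamma/u)Q_2,\qquad\alpha P'=\lambda uQ_1+\alpha Q_2.\]
The series $Q_1,Q_2$ are not both zero; let $\mu=\min_iv_\rho(Q_i)$. Modulo terms with $v_\rho\ge\mu+\frac17$ we obtain
\begin{equation}\label{eqSys}
\varphi Q_1\equiv-\lambda uQ_1+\lambda^{-1}u^{e-1}Q_2,\qquad\varphi Q_2\equiv\lambda uQ_1.
\end{equation}

\textbf{The leading exponents.} Solving~\eqref{eqSys} for $Q_1$ and $Q_2$ shows that $\min_iv_{q\rho}(Q_i)\le\mu+e\rho$. Choose a term of $Q_1$ or $Q_2$ that attains this minimum. Let $t_0$ be its exponent, and scale $P$ so that its coefficient is a unit. Then
\[q\rho t_0\le\mu+e\rho\le\rho t_0+e\rho,\]
so $t_0\le1/r$. The error terms in~\eqref{eqSys} have coefficients of positive valuation at the exponent $qt_0$. So some $Q_i$ has a coefficient of valuation at most $0$ at an exponent at most $qt_0-1$. By minimality $qt_0-1\ge t_0$. Thus $t_0>0$ and $\mu>-\frac1{80}$.

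It follows that, at exponents below $q/10$, the error terms have coefficients of positive valuation, while the coefficients of $Q_1$ and $Q_2$ have valuation greater than $-\frac17$ and so are integral. We may therefore reduce~\eqref{eqSys} modulo the maximal ideal in this range. Let $t_i$ be the least exponent in this range at which $Q_i$ has a unit coefficient, or $\infty$ if there is none. Since $\min(t_1,t_2)\le1/r$, the second congruence gives
\[qt_2=1+t_1\le q/r.\]
By the first congruence, the least of $qt_1$, $1+t_1$, $e-1+t_2$ occurs twice. We cannot have $qt_1=e-1+t_2\le1+t_1$, as this would give both $t_1\le1/(q-1)$ and $t_1>(e-1)/q$. Hence
\[t_1=\frac1{q-1}\qquad\text{or}\qquad t_2=\frac{e-1}{q-1}.\]
Every exponent of $Q_1$ or $Q_2$ is congruent modulo $\ZZ$ to an exponent of $P$ or of $\varphi P$. So $P$ has an exponent $t$ with $(q-1)t\in\ZZ[1/p]$, and $\Vb$ is reducible by lemma~\ref{lemIn}.\qed

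\section{Final remarks}\label{secFinal}

\textbf{The inertial weights.} The proof of theorem~\ref{thm1} shows that inertia acts on $\Vb$ by $\omega_{2f}^n\oplus\omega_{2f}^{qn}$, where $\omega_{2f}$ is the fundamental character of level $2f$ and $n=(q^2-1)x$. The scalar alternative does occur: by lemma~\ref{lemDes} it holds whenever $q+1$ divides $h$ and $s\ge h/(q+1)$. Half-integer slopes must be excluded in (i) already for $F=\QQ_p$, as Buzzard and Gee found for $s=\frac12$ and $k\equiv3\bmod p-1$ (see~\cite{BG13}).

\textbf{Odd weights over $\QQ_p$.} The theorem of~\cite{Ars} also covers certain odd $k$, and these cases follow from the same argument. Let $F=\QQ_p$ with $p$ odd, let $s\notin\ZZ$, and let $h=(p-1)N+b$ with $b$ even and $2\lceil s\rceil+2\le b\le p-1$.

If $s\ge h/(p+1)=w$, then $w\notin\ZZ$, since otherwise $b\equiv2w\bmod p-1$ with $1\le w<s$. If $s<h/(p+1)$, take the state of proposition~\ref{prop}. Suppose that its last upward step has level $n$. Then $(M_n/p,M_n)$ lies strictly below $Y-X=h$ by lemma~\ref{lemFall}, so $M_n\le pN$, and the length is at most $Y_n-X_{n-1}+1\le(p-1)N+1$. This is less than $h-2s$, so there are no upward steps. Hence $(p-1)N+2<Y_n-X_n\le h$ for all $n$. As $w<h/(p-1)\le N+1$, the position is ordinary. For $l>i_0$ we have $Y_{l-1}-X_{l-1}\not\equiv h\bmod2$, so $Y_l-X_{l-1}$ lies strictly between $(p-1)N$ and $(p-1)(N+1)$, and $l$ is not tight. The rest of section~\ref{secProof} then shows that $\Vb$ is irreducible.

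\textbf{What is not settled.} Theorems~\ref{thm1} and~\ref{thm2} determine the best bound on the degree up to a factor $1+o(1)$. They do not decide the question for each individual field with $[F:\QQ_p]\ge q$. In particular, the examples above have large residue degree, and we do not know whether a totally ramified one exists.

\end{document}
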